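\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bC}{\mathbf C}
\newcommand{\s}{\mathsf s}
\newcommand{\n}{\mathsf n}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Pexp}{Pexp}
\DeclareMathOperator{\Texp}{Texp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Bethe Ansatz and the sine-Gordon Hamiltonian]{Bethe Ansatz and the spectrum of the quantum sine-Gordon Hamiltonian. \\ All excited states}
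\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every eigenvalue of the Hamiltonian of the quantum sine-Gordon field theory on a circle is given by the Bethe Ansatz. The result holds in the attractive regime, for generic coupling and quasi-momentum, in every volume and in every topological sector. We construct commuting transfer matrices as bounded operators on the Hilbert space of the continuum theory, and we attach to each joint eigenvector an entire solution of the $Q\widetilde Q$-system. The asymptotics of all these solutions, including Al.~Zamolodchikov's mass--coupling relation, are deduced from the ground state connection of the ODE/IM correspondence. Generically, the solution determines the eigenvector.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ODE/IM correspondence \cite{DT,BLZ01} relates the spectra of integrable quantum field theories to connection problems for linear differential equations. Its two sides meet in a system of functional relations. Masoero, Raimondo and Valeri \cite{MRV1,MRV2} proved that the spectral determinants of certain affine Lie algebra--valued connections satisfy the $Q\widetilde Q$-system, and hence the Bethe Ansatz equations. In those works, the description of the quantum eigenvalues by the same equations is an expectation. It matters most for massive theories, where it predicts the spectrum of an interacting Hamiltonian.

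In the present paper we prove this prediction for all states of the massive deformation of the quantum KdV model. This is the sine-Gordon model
\[
\mc L=\frac1{16\pi}\,\partial_\alpha\varphi\,\partial^\alpha\varphi+2\mu\cos\beta\varphi
\]
on a circle of length $R$, normalized as in \cite{LZ}. We consider the attractive regime $0<\beta^2<\frac12$, which lies below the free fermion point. The space of states splits into sectors $\mc H_{k,\n}$, labelled by the quasi-momentum $k$ and by the topological charge $\n\in\mb Z$. In each sector the Hamiltonian is a self-adjoint operator, whose definition is recalled in Section \ref{sec:ham}. We set
\begin{equation}\label{eq:param}
\begin{gathered}
g=\beta^2,\qquad \xi=\frac g{1-g},\qquad p=gk+\frac{\n}4,\qquad r=MR,\\
M=\frac{2\,\Gamma(\frac\xi2)}{\sqrt\pi\,\Gamma(\frac{1+\xi}2)}
\left(\frac{\pi\mu\,\Gamma(1-g)}{\Gamma(g)}\right)^{\frac1{2-2g}}.
\end{gathered}
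\end{equation}
Thus $M$ is the soliton mass predicted in \cite{Za}.

\begin{definition}\label{def:generic}
The pair $(\beta^2,k)$ is \emph{generic} if $1,g,p$ are linearly independent over $\mb Q$ and $\inf_{j\in\mb Z}\,(1+j^2)\operatorname{dist}(2p+jg,\mb Z)>0$.
\end{definition}
If $\beta^2$ is irrational, this holds for almost every $k$.

\begin{theorem}\label{thm:main}
Let $0<\beta^2<\frac12$, $\mu>0$, $R>0$, $\n\in\mb Z$, and let $(\beta^2,k)$ be generic. Then $\mc H_{k,\n}$ has an orthonormal basis of joint eigenvectors of the energy, of the momentum and of a commutative entire family of bounded operators $\bT(\theta)$. Let $\mc E$, $\mc P$, $T(\theta)$ be the eigenvalues on any vector of this basis. There are entire functions $Q_+,Q_-$, real on the real axis, with the following properties.
\begin{enumerate}[i)]
\item They satisfy $Q_\pm(\theta+i\pi(1+\xi))=e^{\pm2\pi ip/g}Q_\pm(\theta)$ and
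\begin{gather}
Q_+(\theta+\tfrac{i\pi\xi}2)\,Q_-(\theta-\tfrac{i\pi\xi}2)-Q_+(\theta-\tfrac{i\pi\xi}2)\,Q_-(\theta+\tfrac{i\pi\xi}2)=i,\label{eq:QQ}\\
T(\theta)\,Q_\pm(\theta)=Q_\pm(\theta+i\pi\xi)+Q_\pm(\theta-i\pi\xi).\label{eq:TQ}
\end{gather}
\item In closed substrips of $0<\Im\theta<\pi(1+\xi)$, with non-zero constants $C_\pm,C_\pm'$,
\[
Q_\pm(\theta)\exp\left(-\frac{r\cosh\big(\theta-\frac{i\pi(1+\xi)}2\big)}{2\cos\frac{\pi\xi}2}\right)\sim
\begin{cases}C_\pm,&\Re\theta\to+\infty,\\ C'_\pm\,e^{\pm\n\theta/\xi},&\Re\theta\to-\infty.\end{cases}
\]
\item Modulo the period $i\pi(1+\xi)$, all but finitely many zeros $\theta^*$ of $Q_\pm$ are real and simple. Every zero satisfies the Bethe Ansatz equation
\begin{equation}\label{eq:BA}
\frac{Q_\pm(\theta^*+i\pi\xi)}{Q_\pm(\theta^*-i\pi\xi)}=-1,
\end{equation}
and all but finitely many real solutions of \eqref{eq:BA} are zeros.
\item The function $T$ has finitely many zeros $\theta_1,\dots,\theta_d$ in $|\Im\theta|<\frac\pi2$, listed with multiplicity, and
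\begin{equation}\label{eq:energy}
\mc E\pm\mc P=-\frac{M^2R}4\tan\frac{\pi\xi}2+M\sum_{j=1}^d e^{\pm\theta_j}
-\frac M\pi\int_{\mb R}e^{\pm\theta}\log\big|T(\theta+\tfrac{i\pi}2)\big|\,d\theta .
\end{equation}
\end{enumerate}
\end{theorem}

The three terms of \eqref{eq:energy} are the bulk energy, the contribution of the particles and the vacuum polarization. Our second result states that the Bethe Ansatz separates the states.

\begin{theorem}\label{thm:simple}
Fix $R$ and $\n$. For almost every $(\beta^2,k)$ and all but countably many $\mu$, distinct vectors of the above basis have distinct eigenvalues $T(\theta)$, and hence non-proportional functions $Q_+$.
\end{theorem}

A solution of \eqref{eq:BA} with the asymptotics ii), and with finitely many holes and complex roots, is the object encoded by the nonlinear integral equation of \cite{KBP,DDV95}. The description of the excited states of the sine-Gordon model by such solutions was proposed in \cite{FMQR,DDV97,FRT}, on the basis of the light-cone lattice of \cite{DDV87}. Transfer matrices of massive theories were postulated in \cite{BLZfv}. Lukyanov and Zamolodchikov \cite{LZ} obtained functions with the properties i), ii) from the linear problem of the modified sinh-Gordon equation, and identified them with the vacuum $Q$-functions.

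These arguments do not start from the Hamiltonian of the continuum theory. Results which do concern it include convergence theorems \cite{Fr,BR} and the equivalence with free fermions at $\beta^2=\frac12$ \cite{BW}. On the lattice, the spectrum was characterized by Baxter's equation in \cite{NT}. In the conformal limit, the asymptotics of the excited eigenvalues are an assumption of \cite{BLZ04}; real solutions of the Bethe Ansatz at large momentum are classified in \cite{CM}, and the free fermion point is settled in \cite{MR}.

Our proof uses neither a lattice approximation of the sine-Gordon model nor its $S$-matrix. It rests on three observations. First, on a light-like Cauchy surface the Hamiltonian becomes a form-bounded perturbation of the free one, and it commutes with an explicit trace of a chiral and an antichiral monodromy matrix. These matrices are the ones of \cite{BLZ2,BLZ3}. The idea that defects perturbed by fields of both chiralities are conserved in the massive theory is due to Runkel \cite{Ru}. Second, the entries of the monodromy matrix are contractions along certain rays of the spectral plane. The Phragm\'en--Lindel\"of principle then gives sharp operator bounds, which transport the asymptotics of the conformal vacuum eigenvalue, known from the ODE, to all states and all masses. Third, correlation inequalities for the Ising model of Anderson and Yuval \cite{AY} identify the next term of the asymptotics with the Hamiltonian.

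We do not prove that every solution of i)--iii) comes from an eigenvector, and we do not treat non-generic parameters or the repulsive regime.

\medskip

The plan of the paper is the following. In Section \ref{sec:ham} we introduce the vertex operators and pass to the light cone. Section \ref{sec:transfer} contains the construction of the transfer matrices and of the $Q\widetilde Q$-system. In Section \ref{sec:cft} we study the conformal limit, and in Section \ref{sec:asym} the asymptotics of the massive eigenvalues. Theorems \ref{thm:main} and \ref{thm:simple} are proved in Section \ref{sec:proof}.

\subsection*{Parameters of the correspondence}
By scaling, we assume from now on that $R=2\pi$. We write
\[
q=e^{i\pi g},\quad \omega=\pi\xi,\quad \Omega=\pi+\omega,\quad \rho=\frac1{2-2g},\quad \tau=\tan\frac\omega2,\quad
b=\frac{\sqrt\pi\,\Gamma(\frac\xi2)}{\Gamma(\frac{1+\xi}2)}.
\]
The chiral and antichiral spectral parameters $\lambda,\bar\lambda$, and the variable $x$ of the ODE, are related by
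\begin{equation}\label{eq:spectral}
\lambda\bar\lambda=q\mu\sin\pi g,\qquad x=q^{-1}\Gamma(1-g)^2\lambda^2,\qquad w=e^\zeta=b\,x^\rho .
\end{equation}
We define $\bar x,\bar w$ from $\bar\lambda$ in the same way. Bars denote antichiral objects, and complex conjugation is denoted by a star. The shifts of $\zeta$ by $i\omega$ and $i\Omega$ multiply $x$ by $q^2$ and $e^{2\pi i}$ respectively. For $\mu>0$ we have $w\bar w=(r/4)^2$, and the rapidity is defined by $w=\frac r4e^{\theta}$. We regard a function of the spectral parameter indifferently as a function of $x$, $w$ or $\zeta$, and limits in $\mu$ are taken at fixed $x$.

\section{Vertex operators and light-cone Hamiltonians}\label{sec:ham}

\subsection{Vertex operators}
Let $a_n=a_{-n}^*$, $n\neq0$, satisfy $[a_m,a_n]=m\delta_{m+n,0}$. For real $P$, let $\mc F_P$ be a copy of their Fock space, with vacuum $|P\rangle$. On $\mc F=\bigoplus_{m\in\mb Z}\mc F_{p+mg}$ we regard $P$ as an operator, and we denote by $\mathsf U$ the shift $\mc F_P\to\mc F_{P+g}$. For $\sigma=\pm1$ we set
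\begin{gather*}
L_0=\frac{P^2}g+\sum_{n>0}a_{-n}a_n,\qquad Z=e^{2\pi iP},\\
V_\sigma(u)=e^{iuL_0}\,\mathsf U^\sigma\, e^{\sigma\sqrt{2g}\sum_{n>0}a_{-n}/n}\,e^{-\sigma\sqrt{2g}\sum_{n>0}a_n/n}\,e^{-iuL_0}.
\end{gather*}
Then $V_\sigma(u)^*=V_{-\sigma}(u)$, and
\begin{equation}\label{eq:exchange}
\begin{gathered}
ZV_\sigma(u)=q^{2\sigma}V_\sigma(u)Z,\qquad V_\sigma(u+2\pi)=q^2\,V_\sigma(u)Z^{2\sigma},\\
V_\sigma(u)V_{\sigma'}(u')=q^{2\sigma\sigma'}V_{\sigma'}(u')V_\sigma(u)\quad\text{if }0<u-u'<2\pi .
\end{gathered}
\end{equation}
For $u_1>\dots>u_n>u_1-2\pi$ and $m=\sum\sigma_j$, the product $V_{\sigma_1}(u_1)\cdots V_{\sigma_n}(u_n)$ equals
\begin{equation}\label{eq:normal}
\begin{split}
q^{\frac{m^2-n}2}\prod_{i<j}\Big(2\sin\frac{u_i-u_j}2\Big)^{2g\sigma_i\sigma_j}\,
\mathsf U^m\,e^{i(2P+mg)\sum\sigma_ju_j}\\
\times\,{:}\exp\Big(-\sqrt{2g}\sum_{l\ne0}\frac{a_l}l\sum_j\sigma_je^{-ilu_j}\Big){:}\,.
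\end{split}
\end{equation}
A \emph{finite vector} is a finite sum of eigenvectors of $L_0$. We denote by $\mc D$ the span of the vectors $\int f(u)V_{\sigma_1}(u_1)\cdots V_{\sigma_n}(u_n)\phi\,du$, where $\phi$ is finite and $f$ is bounded with compact support. They have finite norm by the first of the following standard estimates, cf. \cite{Fr,LRV}.

\begin{lemma}\label{lem:coulomb}
\begin{enumerate}[i)]
\item There is $C=C(g)$ such that, for finite $\phi,\phi'$,
\[
\int_{[0,2\pi]^n}\big|\langle\phi',V_{\sigma_1}(u_1)\cdots V_{\sigma_n}(u_n)\phi\rangle\big|\,du\le C_{\phi,\phi'}\,C^nn^{gn}.
\]
\item For $\psi,\psi'\in\mc D$ and $0<t\le1$, the integrand which defines the matrix element $\langle V_{\sigma'}(0)\psi',e^{-tL_0}V_\sigma(0)\psi\rangle$ has $L^1$ norm $O(t^{-2g})$.
\item If $s>g$, then $(1+L_0)^{-s}V_\sigma(0)(1+L_0)^{-s}$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
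i) The integrand is at most a polynomial in $n$ times $\Pi=\prod_{i<j}|z_i-z_j|^{2g\sigma_i\sigma_j}$, where $z_j=e^{iu_j}$, and the total charge $m$ is bounded in terms of $\phi,\phi'$. Let $r_j$ be the distance from $z_j$ to its nearest neighbour, and spread the charge $\sigma_j$ over the circle of radius $r_j/2$ about $z_j$. Since the kernel $\log(2/|z-z'|)$ is positive definite on the disc of radius $2$, we obtain
\begin{equation}\label{eq:onsager}
\Pi\le C^{n+m^2}\prod_jr_j^{-g}\le C^{n+m^2}\prod_j\big(t_{j-1}^{-g}+t_j^{-g}\big),
\end{equation}
where the $t_j$ are the gaps between consecutive points. As $2g<1$, Dirichlet's integral bounds the contribution of each of the $n!$ orderings by $C^{n+m^2}/\Gamma((1-g)n)$.

ii) The integrand is bounded by a constant times $\Pi$, where the points of the ket are now placed on the circle of radius $e^{-t}$. Remove repeatedly a closest pair of opposite charges. By the triangle inequality, $\Pi$ is at most a constant times $\prod|z_i-z_j|^{-2g}$, the product being over the removed pairs. Each factor is integrable, except the one which pairs the two fixed points, and this is $O(t^{-2g})$.

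iii) For one oscillator, the unitary $D=e^{\alpha(a^*-a)}$ satisfies
\[
D\,\epsilon^{a^*a}D=e^{-\alpha^2(1+\epsilon)}\,e^{\alpha(1+\epsilon)a^*}\epsilon^{a^*a}e^{-\alpha(1+\epsilon)a},\qquad 0<\epsilon<1.
\]
Hence $\|e^{-tL_0}V_\sigma(0)e^{-tL_0}\|\le\exp\sum_{n>0}\frac{2g}{n(1+e^{2nt})}\le Ct^{-g}$ for $t\le1$. The block of $V_\sigma(0)$ between the spectral shells $1+L_0\asymp2^j$ and $1+L_0\asymp2^l$ therefore has norm at most $C2^{g\max(j,l)}$, and we sum over $j,l$.
\end{proof}

In the ordered exponentials below, the $n$-th term is an integral whose symmetrized weight is at most $C^n/n!$. By part i), these series converge in norm on $\mc D$. They can be multiplied term by term, and their matrix elements can be differentiated with respect to the endpoints of integration.

\subsection{The monodromy matrix}
Let $\mathsf M$ be a space with an orthonormal basis $v_i$ of eigenvectors of an operator $h$, with eigenvalues $h_i$. Let $E_\pm$ be bounded operators with $[h,E_\sigma]=2\sigma E_\sigma$. For $0\le u'-u\le2\pi$ we set, with larger arguments on the left,
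\[
\bL(u',u)=\Pexp\int_u^{u'}\sum_\sigma V_\sigma(s)E_\sigma\,ds,\qquad \bL=\bL(2\pi,0).
\]
The entry $\bL_{ij}$ increases $P$ by $m_{ij}g$, where $m_{ij}=(h_i-h_j)/2$.

\begin{lemma}\label{lem:bounded}
Assume that $E_+=\lambda N$ and $E_-=\lambda N^t$, with $N$ real. Then the entries of $\bL(u',u)$ extend to bounded operators, entire in $\lambda$. They are contractions if $\lambda\in i\mb R\cup iq\mb R$.
\end{lemma}
\begin{proof}
If $\lambda$ is imaginary, the exponent is skew-symmetric, so $\bL(u',u)$ is an isometry. Let $\check\bL$ be obtained by exchanging $N$ and $N^t$. By \eqref{eq:exchange}, reversing an ordered product of $n$ vertex operators of total charge $m$ multiplies it by $q^{n-m^2}$. Hence
\begin{equation}\label{eq:crossing}
\bL_{ij}(\lambda)^*=q^{-m_{ij}^2}\,\check\bL_{ij}(q\lambda^*),
\end{equation}
which settles the case $\lambda\in iq\mb R$. By Lemma \ref{lem:coulomb} i), the matrix elements between finite vectors are $O(\exp C|\lambda|^{1/(1-g)})$, with $C$ independent of the vectors. The four rays bound sectors of opening at most $\pi(1-g)$. By the Phragm\'en--Lindel\"of principle, the matrix elements between finite unit vectors are at most $\exp(C|\lambda|^{1/(1-g)})$.
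\end{proof}

In particular, the operators $\int_u^{u'}V_\sigma(s)\,ds$ are bounded, a known fact (cf. \cite{BMT}). We write $S_\sigma=\int_0^{2\pi}V_\sigma(s)\,ds$.

\subsection{The Hamiltonian}
Let $\bar{\mc F}$ be a second copy of the construction, with $\bar p=p-\n/2$, and let
\[
\mc H=\mc H_{k,\n}=\bigoplus_{m\in\mb Z}\mc F_{p+mg}\otimes\bar{\mc F}_{\bar p+mg}.
\]
On $\mc H$ we have $Z=(-1)^\n\bar Z$. In the coordinates $u=t-\mathsf x$, $v=t+\mathsf x$ of the Minkowski cylinder, the field $2\cos\beta\varphi$ is $O(u,v)=\sum_\sigma V_\sigma(u)\bar V_\sigma(v)$. By \eqref{eq:exchange}, it is periodic in $\mathsf x$ and commutes with itself at space-like separation.

We call surface a piecewise linear graph $t=t(\mathsf x)$ with slopes in $[-1,1]$. If $\Sigma'$ lies above $\Sigma$, we define the time-ordered exponential over the region between them,
\[
\mathbf S(\Sigma',\Sigma)=\Texp\Big(\frac{i\mu}2\iint O\,du\,dv\Big).
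\]
By Lemma \ref{lem:coulomb} i), applied to both chiralities, its $n$-th term has norm $O(C^nn^{(2g-1)n})$ on a finite vector. For real $\mu$, the formal properties of time ordering thus show that these operators are unitary and that $\mathbf S(\Sigma'',\Sigma')\mathbf S(\Sigma',\Sigma)=\mathbf S(\Sigma'',\Sigma)$. This relation defines them for all pairs of surfaces. It follows that
\[
U_\Sigma(u,v)=e^{-i(uL_0+v\bar L_0)}\,\mathbf S\big(\Sigma+(u,v),\Sigma\big)
\]
is a strongly continuous unitary representation of $\mb R^2$, and that $\mathbf S(\Sigma',\Sigma)$ intertwines $U_\Sigma$ with $U_{\Sigma'}$.

For $\Sigma=\{t=0\}$, the operator $U_\Sigma(t,t)$ is the Dyson series of
\[
H=L_0+\bar L_0-2\mu\int_0^{2\pi}\cos\beta\varphi\,d\mathsf x,
\]
and the Hamiltonian $H$ is by definition its generator. The energy is $H-\frac1{12}$ and the momentum is $L_0-\bar L_0$. From now on we use instead the surface $\Sigma$ which bounds the future of the origin, and we write $U_\Sigma(u,v)=e^{-i(uH_++vH_-)}$. The pair (energy, momentum) is unitarily equivalent to $(H_++H_--\frac1{12},\,H_+-H_-)$.

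\begin{proposition}\label{prop:lightcone}
As sums of quadratic forms,
\[
H_+=L_0+\mu W,\qquad H_-=\bar L_0+\mu\bar W,\qquad H_++H_-=L_0+\bar L_0+\mu(W+\bar W),
\]
where $W=-\frac12\sum_\sigma V_\sigma(0)\bar S_\sigma$ and $\bar W=-\frac12\sum_\sigma S_\sigma\bar V_\sigma(0)$. The third operator is a self-adjoint holomorphic family of type (B), with compact resolvent.
\end{proposition}
\begin{proof}
Since $g<\frac12$, Lemmas \ref{lem:coulomb} iii) and \ref{lem:bounded} show that $W$ and $\bar W$ are form-bounded by $L_0$ and $\bar L_0$, with relative bound zero. The surface $\Sigma$ consists of the segments $\{0\}\times[0,2\pi]$ and $[0,2\pi]\times\{0\}$. Foliating the region of integration by translates of $\Sigma$, we see that $U_\Sigma(t,0)$, $U_\Sigma(0,t)$ and $U_\Sigma(t,t)$ are the Dyson series of the three sums.

Replace $V_\sigma(0)$ by the bounded operator $\delta^{-1}\int_0^\delta V_\sigma$, and likewise for $\bar V_\sigma(0)$. As $\delta\to0$, the regularized sums converge in the norm resolvent sense by Lemma \ref{lem:coulomb} iii). Their Dyson series converge on finite vectors by Lemma \ref{lem:coulomb} i) and dominated convergence. This identifies the generators.
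\end{proof}

\begin{remark}
The same convergence of Dyson series shows that $H$ is the strong resolvent limit of the Hamiltonians in which $V_\sigma$ and $\bar V_\sigma$ are smeared over a length $\delta$.
\end{remark}

\section{Transfer matrices and the $Q\widetilde Q$-system}\label{sec:transfer}

\subsection{Transfer matrices}
Let $\mathsf M$ be a weight module over $U_q(\mathfrak{sl}_2)$, with $K=q^h$ and $[\mathsf e,\mathsf f]=[h]$, where $[n]=(q^n-q^{-n})/(q-q^{-1})$. We set
\begin{equation}\label{eq:eval}
X_+=q^{-1}\lambda\,\mathsf e,\quad X_-=q^{-1}\lambda\,\mathsf f,\qquad F_+=\bar\lambda\,\mathsf f,\quad F_-=\bar\lambda\,\mathsf e.
\end{equation}
This is an evaluation representation of $U_q(\widehat{\mathfrak{sl}}_2)$. By \eqref{eq:spectral},
\begin{equation}\label{eq:XF}
[F_{\sigma'},X_\sigma]=\tfrac{i\mu}2\,\delta_{\sigma\sigma'}(K^\sigma-K^{-\sigma}).
\end{equation}
We form $\bL$ with $E_\sigma=K^\sigma X_\sigma$ and $\bar\bL$ with $\bar E_\sigma=F_\sigma^t$, and we define on $\mc H$
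\begin{equation}\label{eq:defT}
\bT_{\mathsf M}=\tr_{\mathsf M}\big(Z^{-h}\,\bL\,\bar\bL^t\big)=\sum_{i,j}Z^{-h_i}\,\bL_{ij}\bar\bL_{ij}.
\end{equation}
For $\mathsf M=\mb C^2$ we write $\bT(x)$. In this case $E_+=\lambda\mathsf e$, $E_-=\lambda\mathsf f$, and similarly for $\bar E_\pm$. By Lemma \ref{lem:bounded}, $\bT(x)$ is bounded and holomorphic in $(x,\mu)\in\mb C^*\times\mb C$. Expanding $\bar\bL$, we get
\begin{equation}\label{eq:expand}
\bT=\bT_0+\bar\lambda\sum_\sigma B_\sigma\bar S_\sigma+O\big(|\bar\lambda|^2\max\|\bL_{ij}\|\big),
\end{equation}
where $B_+=Z^{-1}\bL_{12}$, $B_-=Z\bL_{21}$, and $\bT_0=Z^{-1}\bL_{11}+Z\bL_{22}$ is the transfer matrix of the quantum KdV model, acting on $\mc F$.

\begin{proposition}\label{prop:T}
Let $\mu$ and $p$ be real.
\begin{enumerate}[i)]
\item $\bT_{\mathsf M}\bT_{\mathsf M'}=\bT_{\mathsf M\otimes\mathsf M'}$, for the coproduct
\[
X_\sigma\mapsto X_\sigma\otimes1+K^{-\sigma}\otimes X_\sigma,\qquad F_\sigma\mapsto F_\sigma\otimes K^\sigma+1\otimes F_\sigma.
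\]
\item The operators $\bT(x)$ commute with each other and with $e^{-isH_\pm}$, and $\bT(x)^*=\bT(x^*)$.
\item Between finite vectors of $\mc F$,
\begin{equation}\label{eq:comm}
[V_\sigma(0),\bT_0]=\frac{2q\sin\pi g}\lambda\,[L_0,B_\sigma].
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
On the tensor product, $E_\sigma$ acts as $E_\sigma\otimes K^\sigma+1\otimes E_\sigma$. Move to the left the vertex operators attached to the first factor. By \eqref{eq:exchange}, $\bL_{ik,jl}=q^{m_{ij}h_k}\bL_{ij}\bL_{kl}$, and the same holds for $\bar\bL$. Since $\bL_{ij}Z^{-h_k}=q^{2m_{ij}h_k}Z^{-h_k}\bL_{ij}$, part i) follows. The two tensor products of two generic two-dimensional evaluation representations are isomorphic \cite{CP}, so the $\bT(x)$ commute. The formula for the adjoint follows from \eqref{eq:crossing} and from $\bL_{ij}Z^{-h_i}=q^{2m_{ij}^2}Z^{-h_i}\bL_{ij}$, which holds for $\mathsf M=\mb C^2$.

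We turn to the Hamiltonians. By \eqref{eq:exchange}, $\bL(u'',u')$ commutes with $V_\sigma(u)K^{\sigma}$ if $[u',u'']\subset[u,u+2\pi]$, and with $V_\sigma(u)K^{-\sigma}$ if $[u',u'']\subset[u-2\pi,u]$. Let $\Theta=\bar\bL^t$ and $e_\sigma=\frac{i\mu}2\bar S_\sigma$. Then
\begin{equation}\label{eq:star}
e_\sigma\Theta K^\sigma-K^{-\sigma}\Theta\, e_\sigma=[\Theta,X_\sigma].
\end{equation}
Indeed, both sides are the transpose of
\[
\frac{i\mu}2\int_0^{2\pi}\bar\bL(2\pi,v)\,(K^\sigma-K^{-\sigma})\bar V_\sigma(v)\,\bar\bL(v,0)\,dv,
\]
the left one by the above commutation rules and the right one by \eqref{eq:XF}.

Now let $\bL_s=\bL(s+2\pi,s)$ and $\bT_{[s]}=e^{isL_0}\bT e^{-isL_0}=\tr(Z^{-h}\bL_s\Theta)$. We move $V_\sigma(s)$ to the left by means of \eqref{eq:exchange}, and we use the cyclicity of the trace with respect to numerical matrices. This gives
\begin{align*}
\partial_s\bT_{[s]}&=\sum_\sigma V_\sigma(s)\tr\big(Z^{-h}\bL_s\,[\Theta,X_\sigma]\,K^{-\sigma}\big),\\
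[V_\sigma(s)e_\sigma,\bT_{[s]}]&=V_\sigma(s)\tr\big(Z^{-h}\bL_s\,(e_\sigma\Theta K^\sigma-K^{-\sigma}\Theta e_\sigma)\,K^{-\sigma}\big).
\end{align*}
By \eqref{eq:star}, $\partial_s\bT_{[s]}=\sum_\sigma[V_\sigma(s)e_\sigma,\bT_{[s]}]$. This means that $\bT$ commutes with $e^{-isH_+}=e^{-isL_0}\Pexp\int_0^s\sum_\sigma V_\sigma e_\sigma$. The term of first order in $\mu$ of the differential equation is \eqref{eq:comm}. Finally, since $Z=(-1)^\n\bar Z$, exchanging the two chiralities in \eqref{eq:defT} only multiplies $\bT$ by $(-1)^\n$. Hence $\bT$ commutes with $e^{-isH_-}$ as well.
\end{proof}

By Proposition \ref{prop:lightcone} and \cite[Theorem VII.3.9, Remark VII.4.22]{Ka}, the operator $H_++H_-$ has an orthonormal eigenbasis which is real analytic in $\mu\in\mb R$, with values in the form domain. Group the vectors whose eigenvalues coincide identically. Each group spans a full eigenspace for all but countably many $\mu$. On it, $H_\pm$ and $\bT(x)$, $x\in\mb R^*$, act as commuting analytic Hermitian matrices, which we diagonalize by repeated use of Rellich's theorem.

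We thus obtain an analytic orthonormal basis of joint eigenvectors. We call each of its vectors $\Psi(\mu)$ a \emph{branch}. We denote its eigenvalues by $\mc E_\pm(\mu)$ and $T(x)=T(x;\mu)$. They extend, together with $\Psi(\mu)$, to a complex neighbourhood of the real $\mu$ axis.

\subsection{The $Q\widetilde Q$-system}
We now assume that $(\beta^2,k)$ is generic. As in \cite{BLZ3}, the $Q$-functions are obtained from traces over Verma modules.

\begin{proposition}\label{prop:Q}
Fix a branch and a real $\mu$. There are entire functions $Q_\pm(\zeta)$, real on the real axis, which satisfy the relations of Theorem \ref{thm:main} i) in the variable $\zeta$. Each of them is determined up to a constant by \eqref{eq:TQ} and by its quasi-periodicity. As $\Re\zeta\to+\infty$, they are $O(\exp C|w|)$, and
\begin{equation}\label{eq:lines}
\tfrac12\le|Q_+(\zeta)Q_-(\zeta)|\le C|w|^4\qquad\text{on }\Im\zeta=\pm\tfrac\omega2 .
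\end{equation}
They can be chosen locally continuous in $\mu$, and the bounds are locally uniform.
\end{proposition}
\begin{proof}
Given $\zeta_1,\zeta_2$, let $\mathsf M(\zeta_1,\zeta_2)$ be the Verma module of highest weight $\eta=\frac{\zeta_1-\zeta_2}{i\omega}-1$, with spectral parameter $\zeta=\frac12(\zeta_1+\zeta_2)$. It has a basis $v_n$, $n\ge0$, with $h_n=\eta-2n$ and $\mathsf{ef}\,v_{n-1}=[n][\eta+1-n]v_{n-1}$. Let $\phi\in\mc F_P\otimes\bar{\mc F}_{\bar P}$ be a finite unit vector, and let $x_1,x_2$ correspond to $\zeta_1,\zeta_2$. Then
\begin{equation}\label{eq:modes}
q^{-2m\eta}\,\bL_{n,n+m}\bar\bL_{n,n+m}\,\phi=\sum_{j\in\mb Z}q^{2nj}\phi_{j,m}\,,\qquad n\ge0,
\end{equation}
with $\phi_{j,m}$ independent of $n$. Indeed, a term with $2N$ vertex operators is a closed path of length $2N$ starting at $v_n$. Its coefficient is a monomial in $\lambda,\bar\lambda$, times $q^{mh_n-m^2}$, times $N$ factors $[n'][\eta+1-n']$. Paths which leave the module contain the factor $[0]=0$. Such terms therefore have $|m|\le N$ and $|j|\le2N$, and they are Laurent polynomials of degree at most $N$ in each of $x_1^{\pm1},x_2^{\pm1}$. By Lemma \ref{lem:coulomb} i), their coefficients have total norm $O(C^NN^{(2g-2)N})$.

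We define the trace \eqref{eq:defT} term by term, by Abel summation over $n$:
\begin{equation}\label{eq:abel}
\bT_{\mathsf M(\zeta_1,\zeta_2)}\phi=e^{-2\pi iP\eta}\sum_{j,m}\frac{\phi_{j,m}}{1-e^{4\pi iP}q^{4m+2j}} .
\end{equation}
By Definition \ref{def:generic}, the inverse denominators are $O(1+j^2+m^2)$, so the series converges. We choose $\phi$ not orthogonal to $\Psi$ and set
\[
\mc Q(\zeta_1,\zeta_2)=\langle\Psi,\bT_{\mathsf M(\zeta_1,\zeta_2)}\phi\rangle/\langle\Psi,\phi\rangle.
\]
This function is entire. It is multiplied by $e^{-2\pi ip/g}$, respectively $e^{2\pi ip/g}$, when $\zeta_1$, respectively $\zeta_2$, is shifted by $i\Omega$. It is $O(\exp C|w|)$ in each variable.

We use the usual fusion rule \cite{CP,BLZ3}. For generic $\eta$ and $a=1,2$, the representation $\mb C^2(\zeta_a)\otimes\mathsf M(\zeta_1,\zeta_2)$ is an extension of the two Verma modules obtained by replacing $\zeta_a$ with $\zeta_a\pm i\omega$. The submodule is generated by the vector of weight $\eta+1$ if $a=1$, and by the common kernel of $X_+$ and $F_-$ in weight $\eta-1$ if $a=2$. By Proposition \ref{prop:T} i), whose proof is not affected by Abel summation, $\mc Q$ satisfies \eqref{eq:TQ} in each variable. Moreover, the quotient of the Verma module of weight $0$ by that of weight $-2$ is trivial, whence
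\begin{equation}\label{eq:wr}
\mc Q(\zeta+\tfrac{i\omega}2,\zeta-\tfrac{i\omega}2)-\mc Q(\zeta-\tfrac{i\omega}2,\zeta+\tfrac{i\omega}2)=1 .
\end{equation}

Consider two entire solutions of \eqref{eq:TQ} with the same multiplier $e^{\pm2\pi ip/g}$. Their discrete Wronskian is $i\omega$-periodic and has multiplier $e^{\pm4\pi ip/g}$. Its Fourier modes $e^{2n\zeta/\xi}$ have multipliers $e^{2\pi in/g}$, so it vanishes by genericity. The ratio of the two solutions then has the incommensurable periods $i\omega$ and $i\Omega$, and it is constant.

It follows that $\mc Q(\zeta_1,\zeta_2)=i\,Q_-(\zeta_1)Q_+(\zeta_2)$, and \eqref{eq:wr} becomes \eqref{eq:QQ}. Since $T$ is real, the same uniqueness allows us to choose $Q_\pm$ real. Now \eqref{eq:QQ} reads
\begin{equation}\label{eq:im}
\Im\big(Q_+(\zeta)\,Q_-(\zeta)^*\big)=\tfrac12\qquad\text{on }\Im\zeta=\tfrac\omega2,
\end{equation}
which gives the lower bound in \eqref{eq:lines}.

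For the upper bound we take $\zeta_1=\zeta_2$, that is $\eta=-1$. We may choose $\mathsf f v_{n-1}=i[n]v_n$ and $\mathsf e=\mathsf f^t$. Conjugation by the unitary $q^{h^2/4}$ turns $\lambda\mathsf e,\lambda\mathsf f$ into $E_+,E_-$. Thus Lemma \ref{lem:bounded} applies to $\bL$ and $\bar\bL$, with parameters $i\lambda$ and $i\bar\lambda$. On $\Im\zeta=\pm\omega/2$, both parameters belong to $i\mb R\cup iq\mb R$. The left hand side of \eqref{eq:modes} then has norm at most $1$, and averaging over $n$ gives $\|\phi_{j,m}\|\le1$. By the bound on the coefficients, also $\|\phi_{j,m}\|\le 2^{-|j|-|m|}e^{C|w|}$. Splitting \eqref{eq:abel} at $|j|+|m|=C'|w|$, we obtain $\mc Q(\zeta,\zeta)=O(|w|^4)$.
\end{proof}

\section{The conformal limit}\label{sec:cft}

We now study $\bT_0$, starting from its representation as an Ising model \cite{AY}. Let $\s$ range over the piecewise constant functions from the circle to $\{\pm1\}$. To a function with $2n$ jumps, of sizes $2\sigma_j$ at the points $u_j$, we give the weight
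\[
d\mathsf w_x(\s)=(\lambda^2/q)^n\prod_{i<j}\big|2\sin\tfrac{u_i-u_j}2\big|^{2g\sigma_i\sigma_j}\,du,
\]
which is positive for $x>0$. Summation by parts in \eqref{eq:normal} gives
\begin{equation}\label{eq:ising}
\bT_0=\int d\mathsf w_x(\s)\;{:}\exp\Big(-i\int_0^{2\pi}\s(u)J(u)\,du\Big){:}\,,\qquad J(u)=P+\sqrt{\tfrac g2}\sum_{n\ne0}a_ne^{-inu}.
\end{equation}
The two summands of $\bT_0$ correspond to the two values of $\s(0)$. The eigenvalue on $|p\rangle$ is
\begin{equation}\label{eq:Tvac}
T^{\rm vac}(x;p)=\int d\mathsf w_x(\s)\,e^{-ip\int\s}=2\cos2\pi p+\sum_{N\ge1}G_N(p)x^N,
\end{equation}
an even entire function of $p$.

\subsection{The vacuum and the ODE}
In this subsection $g$ is irrational and $p$ is a complex variable. The scalar form of the $\widehat{\mathfrak{sl}}_2$-valued connection of \cite{MRV1,MRV2} is an anharmonic oscillator, which in a logarithmic coordinate reads
\[
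-\psi''(y)+\big(p^2+e^y-x\,e^{gy}\big)\psi(y)=0 .
\]
Its spectral determinant is $A^0(x;p)=\det(1-x\mc K_p)$, where
\[
\mc K_p=e^{gy/2}(-\partial_y^2+e^y+p^2)^{-1}e^{gy/2}
\]
has kernel $2e^{g(y+y')/2}I_{2p}(2e^{y/2})K_{2p}(2e^{y'/2})$ for $y<y'$. We recall the following facts about this ODE \cite{DT,BLZ01}. The function $A^0$ is analytic for $\Re2p>-g$, and with $z=e^{2\pi ip}$ it satisfies
\begin{equation}\label{eq:TQ0}
T^0(x;p)\,A^0(x;p)=zA^0(q^2x;p)+z^{-1}A^0(q^{-2}x;p).
\end{equation}
Here the Stokes multiplier $T^0$ is entire, and even in $p$. Moreover,
\begin{equation}\label{eq:trace}
\tr\mc K_p=\frac{\Gamma(g)\Gamma(1-2g)\,\Gamma(g+2p)}{\Gamma(1-g)\,\Gamma(1-g+2p)} .
\end{equation}
Finally, for $p\ge0$ the zeros of $A^0$ are positive, and in closed subsectors of $|\arg(-x)|<\pi$ one has the WKB expansion (see \cite{Ol} for the error estimates)
\begin{equation}\label{eq:WKB}
\log A^0=\frac{b(-x)^\rho}{\cos\frac\omega2}-\frac pg\log(-x)+\text{const}-\frac{\pi\big(\frac{p^2}g-\frac1{24}\big)+o(1)}{b\,(-x)^\rho\sin\frac\omega2}.
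\end{equation}

The next result is due to Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ01}. We follow their method, and we include the proofs of the properties of the quantum eigenvalue which it requires.

\begin{theorem}\label{thm:vac}
We have $T^{\rm vac}=T^0$. Consequently, for real $p$ and $\Re w\ge0$,
\begin{equation}\label{eq:vacasym}
\log T^{\rm vac}(x;p)=2\tau w-\frac{2\pi}w\Big(\frac{p^2}g-\frac1{24}\Big)+o(w^{-1}),\qquad w\to\infty.
\end{equation}
\end{theorem}
\begin{proof}
Let $A=\sum A_Nx^N=\exp\sum_{N\ge1}\mathsf h_Nx^N$ be the formal solution of \eqref{eq:TQ0} with $T^{\rm vac}$ in place of $T^0$. Thus
\begin{equation}\label{eq:rec}
-4\sin(\pi Ng)\sin\pi(2p+Ng)\,A_N=\sum_{j=1}^NG_jA_{N-j}.
\end{equation}

\emph{Analyticity.} We claim that $A_N$ has no poles in $\Re2p>-g$. By induction, it suffices to consider the points where $2p+Ng$ is a positive integer. Take $\mu=0$ and the vacuum vector in \eqref{eq:abel}. The sum is then a power series in $x_1,x_2$, and its restriction to $x_1=0$ solves the equation defining $A(x_2)$. In this limit $\lambda^2[n][\eta+1-n]$ is a multiple of $x_2(1-q^{2n})$. Therefore
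\[
A_N=\sum_{j=0}^Nc_{N,j}(p)\,\frac{1-z^2}{1-z^2q^{2j}},\qquad c_{N,j}\text{ entire}.
\]
The coefficient $c_{N,N}$ is obtained by keeping only $q^{2n}$ in each factor, that is, from operators satisfying $E_+E_-=q^2E_-E_+$. For these, $V_+(u)E_+$ commutes with $V_-(u')E_-$ when $u>u'$. Hence all the $V_+$ can be moved to the right, where they produce the vector
\[
\int_{2\pi>u_1>\dots>u_N>0}V_+(u_1)\cdots V_+(u_N)|p\rangle\,du .
\]
By \eqref{eq:normal}, the integrand is symmetric. It is the product of a translation invariant function, of $e^{i(2p+Ng)\sum u_j}$, and of a power series in the $e^{iu_j}$. If $2p+Ng$ is a positive integer, the integral vanishes by rotation invariance. This proves the claim. Since $G_j=O(e^{2\pi|\Im p|})$, it now follows from \eqref{eq:rec} that $\mathsf h_N$ is bounded in $\Re p\ge0$.

\emph{Decay.} Let $p\to\infty$ along $\arg p=\pi/4$. In $zG_N$, the $N$ arcs on which $\s=-1$ carry the factor $e^{2ip\cdot\text{length}}$. Rescale their lengths by $|p|$. By \eqref{eq:onsager} and dominated convergence, $zG_N\sim(zG_1)^N/N!$ and $|zG_1|\asymp|p|^{2g-1}$. As $zT^{\rm vac}=A(q^{-2}x)/A(x)+O(z^2)$ coefficientwise, we get
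\begin{equation}\label{eq:decay}
\mathsf h_N=o\big(|p|^{(2g-1)N}\big),\qquad N\ge2.
\end{equation}
The coefficients $\mathsf h^0_N=-\frac1N\tr\mc K_p^N$ of $\log A^0$ satisfy \eqref{eq:decay} too. Indeed, on this ray they are bounded by a constant times $\|\mc K_{|p|}\|^{N-1}\tr\mc K_{|p|}$, and $\|\mc K_{|p|}\|\le|p|^{2g-2}$. By the integral representations of the Bessel functions, the kernel of $\mc K_p$ is bounded by $Ce^{C|p|}$ times that of $\mc K_0$ for $\Re p\ge0$. Hence $\mathsf h^0_N$ is of exponential type there.

\emph{Comparison.} Euler's integral gives
\[
G_1=\frac{4\pi^2\,\Gamma(1-2g)}{\Gamma(1-g)^2\,\Gamma(1-g+2p)\Gamma(1-g-2p)},
\]
so $\mathsf h_1=\mathsf h_1^0$ by \eqref{eq:trace} and \eqref{eq:rec}. Let $N\ge2$, assume that $\mathsf h_j=\mathsf h^0_j$ for $j<N$, and set $\delta=\mathsf h_N-\mathsf h^0_N$. By \eqref{eq:rec}, $\delta(p)\sin\pi(2p+Ng)$ is even. With $\alpha=\lceil Ng\rceil-Ng\in(0,1)$, the function
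\[
\delta(p)\,\Gamma(2p+\alpha)/\Gamma(2p+1-\alpha)
\]
is thus even. It is analytic in $\Re p\ge0$, hence entire of exponential type. It tends to zero along the rays $\arg p=\pm\frac\pi4,\pm\frac{3\pi}4$, by \eqref{eq:decay} and the inequality $2\lceil Ng\rceil-1\le N$. By the Phragm\'en--Lindel\"of principle it vanishes. This proves that $T^{\rm vac}=T^0$.

Away from the positive axis, \eqref{eq:vacasym} follows from \eqref{eq:TQ0} and \eqref{eq:WKB}, one term of \eqref{eq:TQ0} being exponentially smaller than the other. Near that axis we use the Phragm\'en--Lindel\"of principle again.
\end{proof}

\subsection{The excited levels}
We return to generic $(\beta^2,k)$, and we set $\bC=e^{-2\tau w}\bT_0$.

\begin{proposition}\label{prop:sharp}
Let $\mathsf M=\mb C^2$ and $\Re w\ge0$. Then $\|\bL_{ij}\|\le|e^{2\tau w}|$. Moreover, $\|(\bC-1)\phi\|=O(|w|^{g-1})$ for every finite vector $\phi$.
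\end{proposition}
\begin{proof}
The finite vectors have a basis of joint eigenvectors of $P$, $L_0$ and $\bT_0$. By \eqref{eq:ising}, the matrix elements of $\bL_{11}$ and $\bL_{22}$ in this basis are $O(T^{\rm vac}(|x|;0))$. By \eqref{eq:comm}, those of $B_\sigma$ are $O(|\lambda|T^{\rm vac}(|x|;0))$, since the spectra of $L_0$ on $\mc F_P$ and on $\mc F_{P\pm g}$ are disjoint. All these functions of $w$ are thus of exponential type at most $2\tau$. The boundary of the half-plane corresponds to $\lambda\in i\mb R\cup iq\mb R$. The first statement now follows from Lemma \ref{lem:bounded} and the Phragm\'en--Lindel\"of principle.

We use \eqref{eq:comm} once more, noting that $|\lambda|\asymp|w|^{1-g}$. If two basis vectors are connected by a non-zero matrix element of $V_\sigma(0)$, their $\bC$-eigenvalues differ by $O(|w|^{g-1})$. The span of the basis vectors with eigenvalue $1+O(|w|^{g-1})$ is therefore invariant under all Fourier modes of $V_\pm$. It contains $|p\rangle$ by \eqref{eq:vacasym}. These modes generate all finite vectors from $|p\rangle$, by \eqref{eq:normal} and the algebraic independence of the power sums.
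\end{proof}

For $x>0$, let $\mb E$ be the expectation with respect to the probability measure proportional to $\mathsf w_x$.

\begin{proposition}\label{prop:ising}
Let $w$ be real and large. For every complex $f\in L^2(0,2\pi)$,
\begin{equation}\label{eq:gauss}
\big|\mb E\,e^{\int f\s}-1\big|\le e^{C\|f\|^2/w}-1,
\end{equation}
with $C$ independent of $f$ and $w$. Moreover, on every finite vector,
\begin{equation}\label{eq:L0}
\lim_{w\to+\infty}w(\bC-1)=-2\pi\big(L_0-\tfrac1{24}\big).
\end{equation}
\end{proposition}
\begin{proof}
We first approximate $\mathsf w_x$ by ferromagnets. Allow jumps $2\sigma_j\in\{0,\pm2\}$ only at the points $2\pi j/L$, with weight $\exp(-g\sum_{i,j}\sigma_i\sigma_jU(i-j))$. Here $U$ is $L$-periodic, $U(d)=-\log(2\sin\frac{\pi d}L)$ for $0<d<L$, and $e^{-gU(0)}=2\pi|\lambda|/L$. These Riemann sums converge to $\mathsf w_x$, by \eqref{eq:onsager} and dominated convergence. In terms of the spins, they define Ising models in zero field, whose couplings are a positive multiple of the second differences of $U$. For large $L$ the function $U$ is convex on $\{0,\dots,L\}$, so the couplings are non-negative.

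Hence all correlations of $\s$ are non-negative, by the first Griffiths inequality, and Newman's Gaussian inequality \cite{Ne} holds:
\begin{equation}\label{eq:newman}
\Big|\mb E\Big(\int f\s\Big)^{2n}\Big|\le\mb E\Big(\int|f|\s\Big)^{2n}\le(2n-1)!!\,\Big(\mb E\Big(\int|f|\s\Big)^2\Big)^n .
\end{equation}
The odd moments vanish. Let $\hat\s_n=\int\s(u)e^{-inu}du$. By \eqref{eq:Tvac} and \eqref{eq:vacasym}, for every real $P$,
\[
1-\mb E\cos(P\hat\s_0)=\frac{2\pi P^2}{gw}+o(w^{-1}).
\]
Since $|\hat\s_0|\le2\pi$, a small value of $P$ gives $\mb E\,\hat\s_0^2=O(1/w)$. Then \eqref{eq:newman} gives $w\,\mb E\,\hat\s_0^2\to4\pi/g$. The non-negative function $\mb E\,\s(0)\s(u)$ thus has integral $O(1/w)$, and \eqref{eq:gauss} follows from Young's inequality and \eqref{eq:newman}.

The identity \eqref{eq:comm} holds for all real momenta. Choose $2P=-g-1$. Then $|P\rangle$ and $a_{-1}|P+g\rangle$ have the same $L_0$-eigenvalue, and they are connected by $V_+(0)$. So they have the same $\bT_0$-eigenvalue, which by \eqref{eq:ising} means that
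\[
\mb E\,e^{-iP\hat\s_0}=\mb E\,e^{-i(P+g)\hat\s_0}\big(1-\tfrac g2|\hat\s_1|^2\big).
\]
Expanding by means of \eqref{eq:newman}, and using $P^2=(P+g)^2+g$, we find $w\,\mb E|\hat\s_1|^2\to4\pi/g$. The positive measures $w\,\mb E[\s(0)\s(u)]\,du$ therefore concentrate at $u=0$. For a trigonometric polynomial $f$ we conclude that
\[
w\big(\mb E\,e^{-i\int f\s}-1\big)\to-\frac1g\int_0^{2\pi}f^2\,du .
\]
Since $\int{:}J^2{:}\,du=2\pi gL_0$, this proves \eqref{eq:L0}, in view of \eqref{eq:ising} and of \eqref{eq:vacasym} at $p=0$.
\end{proof}

\section{Asymptotics of the eigenvalues}\label{sec:asym}

We fix a branch $\Psi(\mu)$. We write $\zeta=\varrho+iy$, we let $\varrho\to+\infty$, and we set $f^\pm(\zeta)=f(\zeta\pm i\omega)$. A quantity is \emph{negligible} if it is $O(\exp(-\delta e^\varrho))$ for some $\delta>0$. All estimates are uniform for $y$ in compact subsets of the indicated range.

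\begin{proposition}\label{prop:Tasym}
For $|y|\le\frac\pi2$, locally uniformly for $\mu$ in a complex neighbourhood of $\mb R$,
\[
\hat T:=e^{-2\tau w}T=1+O(|w|^{g-1}).
\]
\end{proposition}
\begin{proof}
We have $\bar\lambda=O(|w|^{g-1})$. By \eqref{eq:expand} and Proposition \ref{prop:sharp}, $e^{-2\tau w}\bT=\bC+O(|w|^{g-1})$ in norm. Take the matrix element between $\Psi(\mu)$ and a finite vector $\phi$ not orthogonal to it, and apply Proposition \ref{prop:sharp} to $\bC(w)^*\phi=\bC(w^*)\phi$.
\end{proof}

To pass from $T$ to $Q_\pm$ we need an elementary lemma.

\begin{lemma}\label{lem:diff}
Let $f$ be holomorphic and $O(e^{A\varrho})$ for $y_1\le y\le y_2+\omega$. Let $f^+-f=O(e^{B\varrho})$ for $y_1\le y\le y_2$, where $y_1<y_2$ and $B\notin\frac2\xi\mb Z$. Then
\[
f=\sum_{B<2n/\xi\le A}c_ne^{2n\zeta/\xi}+O(e^{B\varrho}),\qquad y_1<y<y_2+\omega.
\]
\end{lemma}
\begin{proof}
Let $n_0$ be the integer with $n_0-1<B\xi/2<n_0$. Integrate $(f^+-f)(\zeta')$ along a horizontal half-line against $e^{2n_0(\zeta-\zeta')/\xi}/(1-e^{2(\zeta-\zeta')/\xi})$, and continue analytically in $\zeta$. A multiple of the result is $O(e^{B\varrho})$ and has the same difference as $f$. Subtracting it, we obtain an $i\omega$-periodic function, which is a Laurent series in $e^{2\zeta/\xi}$.
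\end{proof}

Let $\Phi(\zeta)=\exp\big(e^{\zeta-i\Omega/2}/\cos\frac\omega2\big)$. Then
\begin{equation}\label{eq:Phi}
\Phi^+=e^{2\tau w}\Phi,\qquad\log|\Phi|=e^\varrho(\sin y-\tau\cos y).
\end{equation}

\begin{proposition}\label{prop:Qasym}
There is an integer $\nu$, independent of $\mu\in\mb R$, such that
\begin{equation}\label{eq:Qasym}
Q_\pm=C_\pm\,e^{\pm2\nu\zeta/\xi}\,\Phi\,(1+o(1)),\qquad0<y<\Omega,
\end{equation}
with $C_\pm\ne0$. Moreover, $Q_\pm^+/(TQ_\pm)-1$ is negligible for $0<y\le\frac\pi2$, locally uniformly in $\mu\in\mb R$.
\end{proposition}
\begin{proof}
Let $G=Q_+Q_-$ and $D_\pm=Q_\pm Q_\mp^-$. The function $G$ is real and $i\Omega$-periodic. By \eqref{eq:QQ}, $D_+-D_-=i$. Since $D_+D_-=GG^-$, we have
\begin{equation}\label{eq:D}
|D_\pm|\le1+|GG^-|^{1/2}.
\end{equation}
Equation \eqref{eq:TQ} gives
\begin{equation}\label{eq:G}
G^+=T^2G-T(D_++D_-)+G^-,\qquad |T^2G|\le C\big(|G^+|+|G^-|+|T|\big).
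\end{equation}
For the inequality, we expand $(Q_+^++Q_+^-)(Q_-^++Q_-^-)$ and note that the two mixed terms have difference $iT$ and product $G^+G^-$.

\emph{Step 1: an upper bound.} Write $f\preceq f'$ if $|f|\le Ce^{C\varrho}|f'|$. By \eqref{eq:lines}, $G\preceq\Phi^2$ on the lines $y=\frac\omega2$ and $y=\pi+\frac\omega2$, where $|\Phi|=1$. By \eqref{eq:D} and the identity in \eqref{eq:G}, the same holds on $y=\frac{3\omega}2$. These three lines bound two strips of width less than $\pi$, and $G/\Phi^2=O(\exp Ce^\varrho)$. By the Phragm\'en--Lindel\"of principle, $G\preceq\Phi^2$ for $\frac\omega2\le y\le\pi+\frac\omega2$.

For $0\le y\le\frac\pi2$, Proposition \ref{prop:Tasym} and \eqref{eq:Phi} give
\begin{equation}\label{eq:sizes}
|T\Phi^2|\asymp e^{2e^\varrho\sin y},\qquad
\Big|\frac{\Phi(\zeta^*+i\omega)}{T\Phi}\Big|\asymp e^{-2e^\varrho\sin y}.
\end{equation}
As $|G^-(\zeta)|=|G(\zeta^*+i\omega)|$, the inequality in \eqref{eq:G} extends the bound $G\preceq\Phi^2$ to $0\le y\le\frac\omega2$.

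\emph{Step 2: the asymptotics of $G$.} Let $0<y\le\frac\pi2$. Then $G^-/(T\Phi)^2$ is negligible. This follows from \eqref{eq:sizes} if $y\le\omega$, and from $|\Phi^-/\Phi|=\exp(-2\tau e^\varrho\cos(y-\omega))$ if $y\ge\omega$. By \eqref{eq:D} and \eqref{eq:sizes}, $D_\pm/(T\Phi^2)$ is negligible too. Therefore $f=G/\Phi^2$ satisfies $f^+=\hat T^2f$ up to a negligible term.

If $f=O(e^{A\varrho})$, then Lemma \ref{lem:diff} applies with $B$ slightly larger than $A-1+g$. Either some $c_n$ is non-zero, or we can replace $A$ by $B$. The lower bound in \eqref{eq:lines} stops this iteration. Hence $G\sim c\,e^{2n\zeta/\xi}\Phi^2$ for $0<y<\frac\pi2+\omega$, with $c\ne0$ and $n\ge0$.

\emph{Step 3: the asymptotics of $Q_\pm$.} By \eqref{eq:TQ}, $Q_\pm^+/Q_\pm=T-D_\mp/G$. So $Q_\pm^+/(TQ_\pm)-1$ is negligible for $0<y\le\frac\pi2$. By Step 2, the functions $l_\pm=\log(Q_\pm/\Phi)$ are holomorphic for large $\varrho$, and $l_++l_-=O(\varrho)$. Since $\Re l_\pm\le Ce^\varrho$, it follows that $l_\pm=O(e^\varrho)$. Moreover,
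\begin{equation}\label{eq:l}
l_\pm^+-l_\pm=2\pi i\nu_\pm+\log\hat T+\text{negligible},\qquad\nu_\pm\in\mb Z.
\end{equation}
As $2/\xi>2$, Lemma \ref{lem:diff} gives $Q_\pm\sim C_\pm e^{2\nu_\pm\zeta/\xi}\Phi$. This extends to $0<y<\Omega$ by the symmetry $Q_\pm(\zeta^*+i\Omega)=e^{\pm2\pi ip/g}Q_\pm(\zeta)^*$, which also yields $C_\pm/C_\pm^*=e^{2\pi i(\pm p-\nu_\pm)/g}$. By genericity, $C_+C_-^*$ is not real. Then \eqref{eq:im} forces $\nu_++\nu_-=0$.

\emph{Step 4: uniformity.} We now know that $n=0$ in Step 2 for every $\mu$, and $|c|\ge\frac12$ by \eqref{eq:lines}. The estimates of Step 2, and the error term in \eqref{eq:l}, are therefore locally uniform in $\mu$. At a fixed large $\zeta$, the left hand side of \eqref{eq:l} is the integral of $l_\pm'$ along a segment, so it is continuous in $\mu$. Hence $\nu=\nu_+$ is constant.
\end{proof}

\begin{proposition}\label{prop:a}
For $|y|<\frac\pi2$, locally uniformly for $\mu$ in a complex neighbourhood of $\mb R$,
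\begin{equation}\label{eq:a}
\log\hat T=\frac{a(\mu)}w+O(|w|^{-3}),
\end{equation}
with $a$ holomorphic. For real $\mu$, the zeros of $Q_\pm$ with large $\varrho$ are, modulo $i\Omega$, real and simple. They are all the large real solutions of \eqref{eq:BA}, and they are located at
\begin{equation}\label{eq:zeros}
w_j=\pi\Big(j\pm\frac{p-\nu}g\Big)+\frac{a+o(1)}{2\pi\tau j},\qquad j\in\mb Z+\tfrac12,\quad j\to+\infty.
\end{equation}
\end{proposition}
\begin{proof}
Let $Y(\varrho;\mu)=T(\varrho+\frac{i\pi}2)T(\varrho-\frac{i\pi}2)-1$. On $y=\frac\pi2$ we have $\zeta+i\omega=\zeta^*+i\Omega$, so $|Q_+^+/Q_+|=1$ for real $\mu$. By Proposition \ref{prop:Qasym}, $Y$ is negligible, uniformly on compact real intervals. It is bounded for complex $\mu$ by Proposition \ref{prop:Tasym}. By the two-constants theorem, it is negligible locally uniformly for complex $\mu$.

Write Cauchy's formula for $\log\hat T$ in a half-strip $|y|\le\frac\pi2$, $\varrho\ge\varrho_0$, with the kernel $1/\sinh(\zeta'-\zeta)$. The two horizontal sides combine into an integral of $\log(1+Y)$, and expanding the kernel gives \eqref{eq:a}.

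By \eqref{eq:l} and Lemma \ref{lem:diff}, the term $o(1)$ in \eqref{eq:Qasym} equals $\frac{a}{2\sin(\omega/2)}e^{-\zeta+i\Omega/2}+O(|w|^{-2})$. For small $|y|$ we obtain
\[
\frac{Q_\pm^-}{Q_\pm^+}=\exp i\Big(2w\mp2\pi\,\frac{p-\nu}g-\frac a{\tau w}+O(|w|^{-2})\Big).
\]
By \eqref{eq:Qasym}, the zeros with large $\varrho$ lie in this region, modulo $i\Omega$. There $T\ne0$, so by \eqref{eq:TQ} they are exactly the points where the above ratio is $-1$. We conclude by Rouch\'e's theorem and the reality of $Q_\pm$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:simple}}\label{sec:proof}

It remains to compute $a$ and $\nu$. Let $\phi=\Psi(0)$ and $\Delta=\mc E_+(0)$. The finite vector $\phi$ is an eigenvector of $L_0$ and of $\bC$, with eigenvalues $\Delta$ and $\hat T_0=\hat T|_{\mu=0}$. By genericity, $L_0$ has disjoint spectra on distinct summands of $\mc F$. Hence $\phi$ belongs to a single $\mc F_P\otimes\bar{\mc F}_{\bar P}$, and $\Delta-P^2/g\in\mb Z$.

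\subsection{The energy}

\begin{proposition}\label{prop:energy}
For every real $\mu$ we have $a(\mu)=-2\pi\big(\mc E_+(\mu)-\frac1{24}\big)$.
\end{proposition}
\begin{proof}
Both sides are analytic, so it suffices to compare their Taylor series at $\mu=0$. Let $w\to+\infty$. Since $|\bar\lambda|^2=O(w^{2g-2})=o(1/w)$, formula \eqref{eq:expand} reads
\[
e^{-2\tau w}\bT=\bC+\mu\bC_1+o(1/w)
\]
in norm, uniformly for bounded $\mu$. The operator $\bC_1$ is self-adjoint, and $[L_0,\bC_1]=[\bC,W]$ by \eqref{eq:comm}. Hence $\bC_1\phi=(L_0-\Delta)^{-1}(\bC-\hat T_0)W\phi$, and
\begin{equation}\label{eq:pair}
(\hat T-\hat T_0)\langle\phi,\Psi(\mu)\rangle=\mu\langle\bC_1\phi,\Psi(\mu)\rangle+o(1/w).
\end{equation}
Let $\Psi(\mu)=\sum\mu^n\Psi_n$. We claim that
\begin{equation}\label{eq:claim}
w\langle\bC_1\phi,\Psi_n\rangle\to-2\pi\langle W\phi,\Psi_n\rangle,\qquad n\ge0.
\end{equation}
Assume the claim. We multiply \eqref{eq:pair} by $w$ and pass to the limit in each Taylor coefficient, which is allowed by the uniformity in \eqref{eq:a}. Using the eigenvalue equation for $H_+$, we get
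\[
(a(\mu)-a(0))\langle\phi,\Psi\rangle=-2\pi\mu\langle W\phi,\Psi\rangle=-2\pi(\mc E_+-\Delta)\langle\phi,\Psi\rangle .
\]
Since $a(0)=-2\pi(\Delta-\frac1{24})$ by \eqref{eq:L0}, the proposition follows.

By \eqref{eq:L0}, the claim holds for the contribution of each level of $\mc F$. We have to justify the summation over the levels. Let $\mc R$ be the inverse of $L_0-\Delta$, extended by zero on its kernel. On each summand of $\mc F$ we can write $\mc R=\int_0^{2\pi}\kappa(s)e^{isL_0}ds$, with $\kappa$ bounded. Therefore $\mc R$ and $\mc RV_\sigma(0)$ preserve $\mc D$. If $\mc E_+=\sum\mu^j\epsilon_j$, then
\[
(L_0-\Delta)\Psi_n=\sum_{j\ge1}\epsilon_j\Psi_{n-j}-W\Psi_{n-1}.
\]
By induction, $\Psi_n$ belongs to the algebraic tensor product $\mc D\otimes\bar{\mc F}$. Modulo the kernel of $L_0-\Delta$, it is a finite sum of vectors $\mc R^jV_\sigma(0)\psi\otimes\bar\psi$ with $j\ge1$ and $\psi\in\mc D$.

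Thus it suffices to show that the limit $w\to+\infty$ can be taken term by term in
\begin{equation}\label{eq:levels}
\sum_{N\ge N_0}\frac{c_N(w)}{(N+\alpha)^{j+1}},\qquad j\ge1,\quad N_0+\alpha>2.
\end{equation}
Here $\alpha$ is a constant, and $c_N(w)$ is the contribution of the level $N$ of one summand of $\mc F$ to $w\langle V_\sigma(0)\psi,(\bC-\hat T_0)V_{\sigma'}(0)\psi'\rangle$, where $\psi,\psi'\in\mc D$.

Let $c(t)=\sum_Nc_Ne^{-Nt}$. We show that, uniformly in large $w$,
\begin{equation}\label{eq:ct}
|c(t)|\le Ct^{-1-2g},\qquad0<t\le1.
\end{equation}
For $t\le1/w$, this follows from $\|\bC\|\le2$ and Lemma \ref{lem:coulomb} ii). Let $t\ge1/w$. Finite vectors are Cauchy integrals of coherent vectors with finitely many modes. By \eqref{eq:normal}, $e^{-tL_0/2}V_\sigma(0)\psi$ is then an integral of coherent vectors on which $a_n$, $n>0$, has eigenvalue $O(e^{-nt/2})$. By \eqref{eq:ising}, the matrix element of $\bC$ between two such vectors is their scalar product times
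\[
e^{-2\tau w}T^{\rm vac}(x;0)\;\mb E\,e^{-i\int f\s},\qquad\text{with }\|f\|^2\le C/t .
\]
By \eqref{eq:gauss} this factor is $1+O(1/tw)$, and so is $\hat T_0$. The estimate of Lemma \ref{lem:coulomb} ii) now gives \eqref{eq:ct}.

The same argument bounds $c(t)$ on the line $\Re t=1$, so that $|c_N|\le Ce^N$ uniformly in $w$. The sum \eqref{eq:levels} equals
\[
\frac1{j!}\int_0^\infty t^je^{-\alpha t}\sum_{N\ge N_0}c_Ne^{-Nt}\,dt.
\]
The integrand converges pointwise, since $c(t)$ is uniformly bounded on every line $\Re t=\text{const}>0$. It is dominated by $Ct^{-2g}$ near $0$ and by $Ct^je^{-t}$ near infinity. As $2g<1$, dominated convergence proves \eqref{eq:claim}.
\end{proof}

\subsection{The exponent}

\begin{proposition}\label{prop:nu}
We have $\nu=0$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:Qasym} we may take $\mu=0$. Then \eqref{eq:abel} shows that $Q_\pm$ is a multiple of $x^{\pm P/g}A_\pm(x)$, where $A_\pm$ is entire of order $\rho<1$ and $A_\pm(0)=1$. Choose the sign for which $p'=\pm(P-\nu)$ is positive. We compare $A=A_\pm$ with $A^0=A^0(\,\cdot\,;p')$.

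Both functions solve an equation of the form \eqref{eq:TQ0}, with $z=e^{2\pi ip'}$. By \eqref{eq:WKB} and \eqref{eq:Qasym}, $A/A^0$ has a finite non-zero limit along the negative axis. Label their zeros $x_j$, $x_j^0$ by $j=\frac12,\frac32,\dots$, in order of increasing modulus. By \eqref{eq:WKB}, the analogue of \eqref{eq:zeros} holds for $A^0$, with $a$ replaced by $-2\pi(p'^2/g-\frac1{24})$. The two labellings are not shifted with respect to each other, since otherwise $A/A^0$ would behave as a non-zero power of $x$. By Proposition \ref{prop:energy}, the corresponding values of $\zeta$ satisfy
\begin{equation}\label{eq:shift}
\zeta_j-\zeta_j^0=-\frac{\epsilon+o(1)}{\pi\tau j^2},\qquad\epsilon=\Delta-\frac{p'^2}g .
\end{equation}

Let $J$ be a large integer, and multiply the Bethe equations $z^2A(q^2x_j)/A(q^{-2}x_j)=-1$ over $j<J$. The factors in which both indices are less than $J$ multiply to $(-1)^Jq^{2J^2}$. We obtain $e^{2i\Sigma_J}=z^{2J}q^{2J^2}$, where
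\[
\Sigma_J=\sum_{j<J<l}\chi(\zeta_j-\zeta_l),\qquad\chi(s)=\frac1{2i}\log\frac{1-q^{-2}e^{s/\rho}}{1-q^2e^{s/\rho}} .
\]
The same holds for $A^0$, so $\Sigma_J-\Sigma_J^0\in\pi\mb Z$.

On the other hand, each fixed $j$ contributes $o(1)$ to $\Sigma_J$ and $\Sigma^0_J$, so the non-real zeros can be ignored. The function $\chi'$ is even and $O(e^{-|s|/\rho})$, with $1/\rho>1$. By \eqref{eq:shift}, $\Sigma_J-\Sigma^0_J$ is a Riemann sum converging to
\[
-\frac\epsilon{\pi\tau}\iint_{0<u<1<v}\chi'\Big(\log\frac uv\Big)\Big(\frac1{u^2}-\frac1{v^2}\Big)du\,dv
=-\frac\epsilon{\pi\tau}\int_{\mb R}\chi'(s)\,s\sinh s\,ds=-\pi\epsilon .
\]
The last integral is the derivative at $\alpha=1$ of
\[
\int_{\mb R}\chi'(s)e^{\alpha s}ds=\pi\,\frac{\sin\frac{\pi\alpha(1-\xi)}2}{\sin\frac{\pi\alpha(1+\xi)}2},
\]
which equals $\pi^2\tau$. Thus $\epsilon\in\mb Z$, that is, $\nu(2P-\nu)/g\in\mb Z$. Since $1,g,p$ are linearly independent over $\mb Q$, we conclude that $\nu=0$.
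\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\mu>0$, so that $\theta=\zeta-\log(r/4)$. We take the basis of branches, and we transport it, together with $\bT$, to the surface $t=0$. Then $\mc E\pm\mc P=2(\mc E_\pm-\frac1{24})$.

Part i) is Proposition \ref{prop:Q}. By \eqref{eq:QQ}, $Q_\pm$ does not vanish at two points differing by $i\omega$, so \eqref{eq:TQ} gives \eqref{eq:BA} at every zero. Propositions \ref{prop:Qasym}, \ref{prop:a} and \ref{prop:nu} prove ii) and iii) for $\Re\theta\to+\infty$.

For the other end we exchange the two chiralities. This replaces $p$ by $\bar p$, which is again generic, and $T(\theta)$ by $(-1)^\n T(-\theta)$. Let $\bar Q_\pm$ be the corresponding functions. Then $e^{\pm\n\theta/\xi}\bar Q_\mp(-\theta)$ solves \eqref{eq:TQ}, with multiplier $e^{\pm2\pi ip/g}$. By Proposition \ref{prop:Q} it is proportional to $Q_\pm$. This completes ii) and iii).

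Finally, let $f(\theta)=T(\theta)e^{-r\tau\cosh\theta}$. By Proposition \ref{prop:Tasym}, $f$ is bounded in the strip $|\Im\theta|\le\frac\pi2$ and tends to $1$ and $(-1)^\n$ at its ends. In particular, it has finitely many zeros there. On the boundary $|f|=|T|$, and $\log|T|$ is negligible by the proof of Proposition \ref{prop:a}. For real $\theta$, the Poisson--Jensen formula reads
\[
\log|f(\theta)|=\sum_{j=1}^d\log\Big|\tanh\frac{\theta-\theta_j}2\Big|+\frac1\pi\int_{\mb R}\frac{\log|T(\theta'+\frac{i\pi}2)|}{\cosh(\theta-\theta')}\,d\theta' .
\]
By Propositions \ref{prop:a} and \ref{prop:energy}, as $\theta\to\pm\infty$,
\[
\log|f(\theta)|=-\Big(\frac{2(\mc E\pm\mc P)}M+\frac{r\tau}2\Big)e^{\mp\theta}+o(e^{\mp\theta}).
\]
The set of zeros is invariant under conjugation. Comparing the coefficients of $e^{\mp\theta}$, we obtain \eqref{eq:energy}. \qed

\subsection{Proof of Theorem \ref{thm:simple}}
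We first show that, for almost every $(g,P)$, the family $\bT_0$ has simple spectrum on each level of $\mc F_P$. By \eqref{eq:ising}, the coefficient of $x$ in $\bT_0-T^{\rm vac}(x;P)$ is a non-zero multiple of
\[
\mathbf G=\int_0^{2\pi}\frac{e^{-2iPs}\,\big(\mathbf N(s)-1\big)}{(2\sin\frac s2)^{2g}}\,ds,
\]
where
\[
\mathbf N(s)=\frac1{2\pi}\int_0^{2\pi}{:}\exp\Big(\sqrt{2g}\sum_{l\ne0}\frac{a_l}le^{-ilu}(e^{-ils}-1)\Big){:}\,du .
\]
On a fixed level, $\mathbf N(s)$ is a trigonometric polynomial with $\mathbf N(0)=1$. So $\mathbf G$ is a real analytic function of $(g,P)\in(0,1)\times\mb R$.

At $g=\frac12$ we use the boson--fermion correspondence \cite[Section 2]{OP}. The operator $\mathbf N(s)$ is diagonal in a basis labelled by partitions. If $\alpha_j,\alpha'_j\in\frac12+\mb Z_{\ge0}$ are the modified Frobenius coordinates of a partition, the eigenvalue is
\[
1+2i\sin\frac s2\,\sum_j\big(e^{is\alpha_j}-e^{-is\alpha'_j}\big).
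\]
The eigenvalues of $\mathbf G$ are then
\[
(1+e^{-4\pi iP})\sum_j\Big(\frac1{2P-\alpha_j}-\frac1{2P+\alpha'_j}\Big),
\]
which are distinct functions of $P$. The discriminant of $\mathbf G$ on each level is therefore a non-zero analytic function, and it vanishes on a null set.

Choose a generic $(\beta^2,k)$ such that $\bT_0$ and its antichiral copy have simple spectrum on each level of each summand of $\mc F$ and $\bar{\mc F}$. Suppose that two branches have the same $T$ for uncountably many $\mu$. By analyticity, they have the same $T$ for all $\mu$. Let $\mu\to0$, first at fixed $x$ and then at fixed $\bar x$. The two vectors $\Psi(0)$ have the same eigenvalues for $\bT_0$ and for its antichiral copy. By \eqref{eq:L0}, they have the same eigenvalues for $L_0$ and $\bar L_0$, so they lie in the same summand and at the same levels. They are then proportional, which contradicts their orthogonality. \qed

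\end{document}
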